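\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\HH{\mathscr H}\def\U{\mathscr U}\def\D{\mathscr D}\def\EE{\mathscr E}
\def\d{{\rm d}}\def\e{{\rm e}}\def\Ent{{\rm Ent}}\def\Var{{\rm Var}}
\def\<{\langle}\def\>{\rangle}\def\nn{\nabla}\def\vv{\varepsilon}\def\ff{\frac}
\newcommand{\wick}[1]{{:}#1{:}}

\title{\bf Log-Sobolev Inequalities and Ultracontractivity for Multi-Component $P(\phi)_2$ and $\phi^4_3$ Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Let $\mu_L$ be a renormalized polynomial field measure on the torus $\T^d$ with ultraviolet cutoff $2^L$. Its Bakry-Emery curvature tends to $-\infty$ as the cutoff is removed. A log-Sobolev inequality uniform in the cutoff is known for the one-component $\phi^4$ interaction, through a correlation inequality of Ising type. We prove it for any number of components, for every polynomial interaction with positive leading part when $d=2$, and for every positive quartic interaction when $d=3$. This includes the $O(N)$ models at all couplings. The gradient may be measured in a Sobolev norm of negative order. We also prove a super log-Sobolev inequality with optimal exponent. Hence the stochastic quantization semigroups are ultracontractive and converge exponentially in Wasserstein distance, uniformly in the cutoff and in the initial state.
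\end{abstract}

\section{Introduction}

Let $\T^d=(\R/2\pi\mathbb Z)^d$, $d\in\{2,3\}$, carry its Haar probability measure, and let $N\ge1$. For $\R^N$-valued functions on $\T^d$ we write $\<\cdot,\cdot\>$ for the $L^2$ inner product and $\|\cdot\|_p$ for the $L^p$ norm. Set $\<k\>=(1+|k|^2)^{1/2}$ and $\|\phi\|_{H^s}^2=\sum_k\<k\>^{2s}|\hat\phi(k)|^2$. Let $\Pi_j$, $j\ge1$, be the projection onto the Fourier modes $|k|_\infty\le2^j$, and let $\Pi_0=0$. For $L\in\mathbb N$, the range $\HH_L$ of $\Pi_L$ is a Euclidean space under $\<\cdot,\cdot\>$, with gradient $\nn$. Let $\gamma_L$ be the centered Gaussian measure on $\HH_L$ with covariance $(1-\Delta)^{-1}$. Each component of the field has covariance function
$$G_L(x)=\sum_{|k|_\infty\le2^L}\<k\>^{-2}\e^{{\rm i}k\cdot x}.$$

Consider a polynomial $P$ on $\R^N$ of degree $2n\ge4$ whose homogeneous part $Q$ of top degree satisfies $Q(y)>0$ for $y\ne0$. Its Wick ordering is $\wick{P}=\exp[-\ff12G_L(0)\Delta_{\R^N}]P$. When $d=2$ we take
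\begin{equation}\label{V2}V_L(\phi)=\int_{\T^2}\wick{P}(\phi(x))\,\d x.\end{equation}
When $d=3$ we assume that $n=2$ and $\deg(P-Q)\le2$, and add the usual second order counterterm:
\begin{equation}\label{V3}
V_L(\phi)=\int_{\T^3}\wick{P}(\phi(x))\,\d x+\ff{\beta_L}2\<\phi,\Lambda\phi\>,\qquad \beta_L=\ff13\int_{\T^3}G_L^3\,\d x,
\end{equation}
where $\Lambda_{aa'}=\ff12\sum_{b,c,e}(\partial_{abce}Q)(\partial_{a'bce}Q)$. In both cases $\mu_L$ is the probability measure proportional to $\e^{-V_L}\gamma_L$. It is reversible for the stochastic quantization equation
\begin{equation}\label{SQ}\d\phi_t=-\{(1-\Delta)\phi_t+\nn V_L(\phi_t)\}\,\d t+\sqrt2\,\d B_t,\end{equation}
where $B_t$ is a Brownian motion on $\HH_L$.

The problem studied here is whether the log-Sobolev inequality
\begin{equation}\label{LS}
\Ent_{\mu_L}(f^2):=\mu_L(f^2\log f^2)-\mu_L(f^2)\log\mu_L(f^2)\le C\mu_L(\|\nn f\|_2^2)
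\end{equation}
holds with $C$ independent of $L$. Curvature conditions do not answer it. Already for $N=1$ and $P(y)=y^4$, the Hessian of $V_L$ at $0$ contains the term $-12G_L(0)$, and the curvature tends to $-\infty$ as $L\to\infty$.

Several results are available for one-component fields. Tsatsoulis and Weber \cite{TW} proved exponential mixing in total variation for the $P(\phi)_2$ dynamics on the torus, and Kunick and Tsatsoulis \cite{KT} obtained gradient estimates for the $\phi^4_2$ dynamics. Mourrat and Weber \cite{MW} showed that the $\phi^4_3$ dynamics comes down from infinity. Bauerschmidt and Bodineau \cite{BB} derived a criterion for log-Sobolev inequalities from the Polchinski equation and applied it to the sine-Gordon model. The closest result to ours is due to Bauerschmidt and Dagallier \cite{BD}. They proved \eqref{LS} for the lattice approximations of the scalar $\phi^4_2$ and $\phi_3^4$ measures, at all couplings in finite volume, and uniformly in the volume when the susceptibility is bounded. Their proof rests on the correlation inequality of Ding, Song and Sun \cite{DSS}, which concerns one-component ferromagnets of Ising type. To our knowledge, \eqref{LS} has remained open for general $P$ and for $N\ge2$, in particular for the $O(N)$ models.

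\

We prove \eqref{LS} for all the models \eqref{V2} and \eqref{V3}, and we show that \eqref{SQ} is ultracontractive uniformly in $L$. The latter appears to be new even for the scalar $\phi^4$ models. Our constants depend on $P$ and on the torus, and we make no claim about the infinite volume limit.

The plan comes from Wang's work \cite{W16} on semigroups with negative curvature. There, superlinear confinement gives ultracontractivity, irreducibility removes the defect from the resulting functional inequality, and exponential estimates in Wasserstein distance follow. A lower curvature bound is still needed in \cite{W16}, for Harnack and short time gradient estimates, and no such bound is uniform in $L$. We carry out the first two steps without it.

To do so, we build two fields from the same Brownian motion, with the frequency scale as time, and join their drifts by a line segment. The cost in the Bou\'e-Dupuis formula \cite{BoD} is a polynomial of degree $2n$ along this segment. If the endpoint is the F\"ollmer drift \cite{F,Le} of a measure, then the value of the polynomial there is the relative entropy, and its slope is controlled by the Fisher information. Markov's inequality for polynomials converts a two-sided bound on the cost into a lower bound on the slope, so no convexity is needed. The same segment gives a quantitative form of irreducibility. Two-sided bounds on the cost were introduced by Barashkov and Gubinelli \cite{BG} to construct the scalar $\phi^4_3$ measure. We use their change of drift and prove the version that we need.

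Section 2 contains the results and some examples. Section 3 develops a dimension-free criterion. It is verified for $d=2$ in Section 4 and for $d=3$ in Section 5, and the corollaries are proved in Section 6.

\section{Main Results and examples}

In this section, constants may depend on $d,N,P$ and on the Sobolev index $s$, but not on $L$.

\subsection{The two-dimensional setting}

\begin{thm}\label{T1} Let $d=2$ and let $V_L$ be given by \eqref{V2}.
\begin{enumerate}
\item[$(1)$] There is a constant $c>0$ such that for all $L\in\mathbb N$ and $f\in C_b^1(\HH_L)$,
\begin{equation}\label{SLS}
\Ent_{\mu_L}(f^2)\le r\mu_L(\|\nn f\|_2^2)+c\big(1+r^{-\ff n{n-1}}\big)\mu_L(f^2),\quad r>0.
\end{equation}
\item[$(2)$] For every $s\in[0,1]$ there is a constant $C>0$ such that for all $L\in\mathbb N$ and $f\in C_b^1(\HH_L)$,
\begin{equation}\label{LSs}\Ent_{\mu_L}(f^2)\le C\mu_L(\|\nn f\|_{H^{-s}}^2).\end{equation}
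\end{enumerate}
\end{thm}

The case $s=0$ is \eqref{LS}. The case $s=1$ is the strongest: it uses the Cameron-Martin gradient, as does Gross's inequality for the free field.

\paragraph{Example 2.1.} For $N=1$ the theorem covers every polynomial of even degree at least four with positive leading coefficient, such as the triple well $P(y)=y^2(y^2-a)^2$. For $N=2$ it covers $P(y)=|y|^{2n}$, which gives the Gibbs measure of the defocusing Wick ordered Schr\"odinger equation on $\T^2$.

\subsection{The three-dimensional setting}

\begin{thm}\label{T2} Let $d=3$ and let $V_L$ be given by \eqref{V3}. Then \eqref{SLS} holds with $n=2$, and \eqref{LSs} holds for every $s\in[0,1)$.
\end{thm}

\paragraph{Example 2.2.} Let $P(y)=g|y|^4+m|y|^2-h\cdot y$ with arbitrary $g>0$, $m\in\R$ and $h\in\R^N$. Then $\Lambda=96(N+2)g^2I$ and, up to an additive constant,
$$V_L(\phi)=\int_{\T^3}\Big(P(\phi)+(N+2)\big\{48g^2\beta_L-2gG_L(0)\big\}|\phi|^2\Big)\d x.$$
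This is the $O(N)$ model in an external field. Theorem \ref{T2} applies to it for every $N$.

\subsection{The semigroup and the continuum limit}

Assume the hypotheses of either theorem, and fix $s$ in the corresponding range. Let $T_t$ be the semigroup of \eqref{SQ}, let $p_t$ be its kernel with respect to $\mu_L$, and let $\mathcal W_{2,s}$ be the quadratic Wasserstein distance induced by $\|\cdot\|_{H^s}$.

\begin{cor}\label{C1} There are constants $c,\lambda>0$ such that for all $L\in\mathbb N$,
\begin{equation}\label{UC}\sup p_t\le\exp\big[c\big(1+t^{-\ff n{n-1}}\big)\big],\quad t>0,\end{equation}
and for every probability measure $\nu$ on $\HH_L$,
\begin{equation}\label{EC}\sup|p_t-1|+\mathcal W_{2,s}(\nu T_t,\mu_L)\le c\e^{-\lambda t},\quad t\ge1.\end{equation}
\end{cor}

A cylinder function is a function $F\circ\Pi_j$ with $j\in\mathbb N$ and $F\in C_b^\infty(\HH_j)$.

\begin{cor}\label{C2} The sequence $(\mu_L)$ is tight in $H^{-1}$, and every limit point $\mu$ satisfies \eqref{SLS} and \eqref{LSs} for cylinder functions. If the form $\mu(\|\nn f\|_2^2)$ on cylinder functions is closable, then the semigroup of its closure is ultracontractive, with the bound \eqref{UC} almost everywhere, and its generator has discrete spectrum and a spectral gap.
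\end{cor}

For $d=2$, the convergence of $\mu_L$ and the closability are classical; see \cite{Si,AR}, where the case $N=1$ is written out. For $d=3$ we do not study these two questions.

\paragraph{Example 2.3.} The exponent $\ff n{n-1}$ in \eqref{SLS} is optimal, even for fixed $L$. Take $\chi\in C_0^\infty(\HH_L)$ with $\int\chi^2=1$ and a constant field $e\ne0$, and define $f$ by $f^2\d\mu_L=\chi(\phi-Re)^2\d\phi$, with the sign of $\chi$. For large $R$ we have $\Ent_{\mu_L}(f^2)\ge c_1R^{2n}$ and $\mu_L(\|\nn f\|_2^2)\le c_2R^{4n-2}$. Choosing $R^{2n-2}=c_1/(2c_2r)$ shows that the last coefficient in \eqref{SLS} must be at least $c_3r^{-n/(n-1)}$ for small $r$.

\section{Preparations}

We first recall how entropy is represented by drifts. We then prove the criterion, and finally fix the decomposition in scales to which it will be applied.

\subsection{Entropy and drifts}

Let $(\HH,\<\cdot,\cdot\>,|\cdot|)$ be a finite-dimensional Euclidean space, and let $(B_t)_{t\in[0,L]}$ be a Brownian motion on $\HH$ with its augmented filtration $(\mathscr F_t)$. Let $J_t$ be deterministic symmetric operators, piecewise constant in $t$, with $\int_0^LJ_t^2\d t$ invertible. Put $W_t=\int_0^tJ_r\d B_r$, and let $\gamma$ be the law of $W_L$. Let $V$ be a polynomial of degree $2n\ge4$ whose leading part is positive away from $0$. After adding a constant to $V$, the measure $\mu=\e^{-V}\gamma$ is a probability measure.

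A \emph{drift} is a progressively measurable $\HH$-valued process $u$ such that $\int_0^L|u_t|^2\d t$ has all moments. Drifts form a vector space $\U$. For $u\in\U$ set
\begin{gather*}
I_t(u)=\int_0^tJ_ru_r\,\d r,\qquad \phi^u=W_L+I_L(u),\\
\ell(u)=V(\phi^u)+\int_0^L\<u_t,\d B_t\>+\ff12\int_0^L|u_t|^2\d t,\\
\Psi(u)=\E\,\ell(u)=\E\Big[V(\phi^u)+\ff12\int_0^L|u_t|^2\d t\Big].
\end{gather*}
For $u,h\in\U$, both $\ell(u+\tau h)$ and $\Psi(u+\tau h)$ are polynomials in $\tau$ of degree at most $2n$. Let $\D=\{f\in C_b^\infty(\HH):\inf f>0,\ \mu(f)=1\}$. The next lemma is known, see \cite{F,BoD,Le}; we include the proof since $V$ is unbounded.

\begin{lem}\label{L1}
\begin{enumerate}
\item[$(1)$] For $u\in\U$ and measurable $F\ge0$ we have $\E[F(\phi^u)\e^{-\ell(u)}]\le\mu(F)$. In particular, $\Psi(u)\ge0$ and $\E|\ell(u)|\le\Psi(u)+2$.
\item[$(2)$] For $f\in\D$ there is $u\in\U$ such that $\phi^u$ has law $f\mu$, $\Psi(u)=\mu(f\log f)$, and
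\begin{equation}\label{DER}\ff{\d}{\d\tau}\Big|_{\tau=0}\Psi(u+\tau h)=\E\<\nn\log f(\phi^u),I_L(h)\>,\quad h\in\U.\end{equation}
\end{enumerate}
\end{lem}

\begin{proof} (1) If $\int_0^L|u_t|^2\d t$ is bounded, Girsanov's theorem gives equality. In general, stop $u$ when $\int_0^t|u_r|^2\d r$ reaches $R$, restrict the expectation to the event that this does not happen, and let $R\to\infty$. For $F=1$ we get $\E\e^{-\ell(u)}\le1$. The last two claims follow from Jensen's inequality and from $|x|\le x+2\e^{-x}$.

(2) The function $\rho=f\e^{-V}$ is positive and has bounded derivatives of all orders. Let $\rho_t(x)=\E\rho(x+W_L-W_t)$ and consider
$$\d Y_t=J_t\d B_t+J_t^2\nn\log\rho_t(Y_t)\,\d t,\quad Y_0=0.$$
The coefficients are locally Lipschitz in space. By Girsanov's theorem, $W$ under $\rho(W_L)\P$ is a non-explosive weak solution. So there is a strong solution $Y$ with the same law. Put $u_t=J_t\nn\log\rho_t(Y_t)$. Then $\phi^u=Y_L$ has law $\rho\gamma=f\mu$. Since $\nn\rho_t(x)=\E(\rho\nn\log\rho)(x+W_L-W_t)$, the Markov property gives
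\begin{equation}\label{FO}u_t=J_t\E\big[\nn\log\rho(Y_L)\,\big|\,\mathscr F_t\big].\end{equation}
As $\nn\log\rho$ has polynomial growth, $u\in\U$. It\^o's formula for $\log\rho_t(Y_t)$ yields $\log\rho(Y_L)=\int_0^L\<u_t,\d B_t\>+\ff12\int_0^L|u_t|^2\d t$, that is, $\ell(u)=\log f(Y_L)$. Hence $\Psi(u)=\mu(f\log f)$. Finally, by \eqref{FO} the derivative in \eqref{DER} equals
$$\E\<\nn V(Y_L),I_L(h)\>+\E\int_0^L\<u_t,h_t\>\d t=\E\<\nn(V+\log\rho)(Y_L),I_L(h)\>.\qedhere$$
\end{proof}

\subsection{A criterion for log-Sobolev inequalities}

Let $\|\cdot\|$ be a norm on $\HH$ with dual norm $\|\cdot\|_*$, let $\EE(f)=\mu(\|\nn f\|_*^2)$, and let $q\ge2$. We assume that there are a drift $u^*$, constants $\kappa\in\R$ and $M\ge1$, and functions $a,b:\U\to[0,\infty)$ with
$$a(\tau h)=\tau^{2n}a(h),\quad b(\tau h)=\tau^2b(h),\quad\tau\ge0,$$
such that $A=a+b$ satisfies, for all $h\in\U$,
\begin{enumerate}
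\item[(i)] $|\Psi(u^*+h)-\kappa-A(h)|\le\ff1{8n^2}A(h)+M$;
\item[(ii)] $\E\|I_L(h)\|^q\le M(1+A(h))$.
\end{enumerate}
In this subsection all constants depend only on $n,q$ and $M$.

By Lemma \ref{L1}, $\Psi\ge0$, and $\Psi$ vanishes at the drift associated with $f=1$. Applying (i) to $h=0$ and to that drift gives $|\kappa|\le M$. Therefore
\begin{equation}\label{TS}\ff12A(h)-2M\le\Psi(u^*+h)\le2A(h)+2M.\end{equation}

\begin{prp}\label{P1} Under {\rm(i)} and {\rm(ii)},
\begin{equation}\label{QLS}\mu(f\log f)\le c+c\,\mu\big(f\|\nn\log f\|_*^{\ff q{q-1}}\big),\quad f\in\D.\end{equation}
Consequently, every bounded Lipschitz function $f$ satisfies
\begin{equation}\label{DLS}\Ent_\mu(f^2)\le c_1\EE(f)+c_1\mu(f^2),\end{equation}
and, if $q>2$,
\begin{equation}\label{SLS'}\Ent_\mu(f^2)\le r\EE(f)+c_1\big(1+r^{-\ff q{q-2}}\big)\mu(f^2),\quad r>0.\end{equation}
\end{prp}

\begin{proof} Let $u$ be the drift associated with $f\in\D$, let $h=u-u^*$, and write $\psi(\tau)=\Psi(u^*+\tau h)$ and $A=A(h)$. The polynomial
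$$R(\tau)=\psi(\tau)-\kappa-\tau^{2n}a(h)-\tau^2b(h)$$
has degree at most $2n$, and by (i) it is bounded on $[0,1]$ by $A/(8n^2)+M$. Markov's inequality states that $\sup_{[0,1]}|R'|\le2m^2\sup_{[0,1]}|R|$ for polynomials of degree at most $m$. Thus $|R'(1)|\le A+8n^2M$, and
$$\psi'(1)=2na(h)+2b(h)+R'(1)\ge A-8n^2M.$$
Let $\mathcal I=\mu(f\|\nn\log f\|_*^{q/(q-1)})$. By \eqref{DER}, (ii), and the inequalities of H\"older and Young,
$$\psi'(1)\le\mathcal I^{\ff{q-1}q}\{M(1+A)\}^{\ff1q}\le\ff12(1+A)+c_2\mathcal I.$$
Hence $A\le c_3(1+\mathcal I)$. Since $\mu(f\log f)=\psi(1)\le2A+2M$, we obtain \eqref{QLS}.

Now use $x^{q/(q-1)}\le1+x^2$, or $x^{q/(q-1)}\le rx^2+r^{-q/(q-2)}$ when $q>2$. Applied to the normalization of $f^2+\vv$, with $\vv\downarrow0$, this gives \eqref{DLS} and \eqref{SLS'} for $f\in C_b^\infty(\HH)$. Mollification extends them to bounded Lipschitz functions.
\end{proof}

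That irreducibility removes the defect in \eqref{DLS} is a known principle, see \cite{A,RW,W14}. We need constants that do not depend on $\HH$, and the segments of drifts provide them.

\begin{prp}\label{P2} Under {\rm(i)} and {\rm(ii)}, $\Ent_\mu(f^2)\le C\EE(f)$ for $f\in C_b^1(\HH)$.
\end{prp}

\begin{proof} By Rothaus's inequality \cite{R},
$$\Ent_\mu(f^2)\le\Ent_\mu\big((f-\mu(f))^2\big)+2\Var_\mu(f).$$
In view of \eqref{DLS}, it suffices to prove $\Var_\mu(F)\le C\EE(F)$ for $F\in C_b^\infty(\HH)$. We may assume that $c_1\ge1$. Put $\delta=\e^{-2c_1}$ and choose $t_-\le t_+$ with
$$\mu(F>t_+)\le\delta\le\mu(F\ge t_+),\qquad\mu(F<t_-)\le\delta\le\mu(F\le t_-).$$

(a) If $\mu(g\ne0)\le\delta$, then Jensen's inequality gives $\Ent_\mu(g^2)\ge\mu(g^2)\log\ff1\delta$, and \eqref{DLS} implies $\mu(g^2)\le\EE(g)$. We apply this to $(F-t_+)^+$ and $(t_--F)^+$. Since $|F-t_-|\le(F-t_+)^++(t_--F)^++t_+-t_-$, we get
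\begin{equation}\label{VA}\Var_\mu(F)\le6\EE(F)+3(t_+-t_-)^2.\end{equation}

(b) Fix $\vv>0$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[t_+,\infty)$ and to $0$ on $(-\infty,t_+-\vv]$. Let $f_+\in\D$ be proportional to $\chi(F)+\delta/8$. Then $f_+\le2/\delta$ and $(f_+\mu)(F\le t_+-\vv)\le1/8$. In the same way, choose $f_-\in\D$ with $f_-\le2/\delta$ and $(f_-\mu)(F\ge t_-+\vv)\le1/8$. Let $u^*+h^\pm$ be the associated drifts, and set
$$\phi^\pm_\tau=\phi^{u^*}+\tau I_L(h^\pm),\qquad\ell^\pm_\tau=\ell(u^*+\tau h^\pm),\quad\tau\in[0,1].$$
We have $\Psi(u^*+h^\pm)\le\log(2/\delta)$. So \eqref{TS} bounds $A(h^\pm)$, and then also $\Psi(u^*+\tau h^\pm)$ for $\tau\in[0,1]$. By Lemma \ref{L1}(1), $\E|\ell_\tau^\pm|\le c$. Since $\ell^\pm_\tau$ is a polynomial in $\tau$, Lagrange interpolation at $2n+1$ fixed points gives $\E\sup_\tau|\ell^\pm_\tau|\le c'$. Together with (ii), this shows that for a constant $K$ the event $\Omega_0$ on which
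$$\sup_{\tau}\ell_\tau^\pm\le K,\quad\|I_L(h^\pm)\|\le K,\quad F(\phi_1^+)>t_+-\vv,\quad F(\phi_1^-)<t_-+\vv$$
has probability at least $1/2$. As $\phi_0^+=\phi_0^-$, on $\Omega_0$ we have
$$t_+-t_--2\vv\le K\sum_\pm\int_0^1\|\nn F(\phi_\tau^\pm)\|_*\d\tau\le K\e^K\sum_\pm\int_0^1\|\nn F(\phi_\tau^\pm)\|_*\e^{-\ell_\tau^\pm}\d\tau.$$
Integrate over $\Omega_0$, use Lemma \ref{L1}(1), and let $\vv\downarrow0$. This gives $t_+-t_-\le4K\e^K\EE(F)^{1/2}$, and \eqref{VA} completes the proof.
\end{proof}

\subsection{Decomposition in scales}

From now on $\HH=\HH_L$, and $V$ is $V_L$ plus the normalizing constant. The time $t$ and the integer $j\in\{1,\dots,L\}$ are always related by $t\in(j-1,j]$. Let
$$D_j=\Pi_j-\Pi_{j-1},\qquad J_t=D_j(1-\Delta)^{-1/2}.$$
Then $\gamma=\gamma_L$. We also regard $J_t$ as a Fourier multiplier on $L^2$, of norm at most $2^{1-j}$. Let $g_t$ be the symbol of $J_t^2$ and $\dot G_t$ its kernel. The components of $W_t$ are independent with covariance function $G_t=\int_0^t\dot G_r\d r$, and
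$$0\le\hat G_t(k)\le\<k\>^{-2}1_{\{|k|_\infty\le2^j\}},\qquad0\le g_t\le4^{1-j}.$$
Wick polynomials of $W_t$ are formed with the variance $G_t(0)$, so they are martingales.

For a drift $u$ we write $Z_t=I_t(u)$ and $z_j=Z_j-Z_{j-1}$. Then $Z_j=\Pi_jZ_L$ and $z_j=D_jZ_L$. By M. Riesz's theorem on partial Fourier sums,
\begin{equation}\label{RI}\|Z_j\|_p\le C_p\|Z_L\|_p,\quad1<p<\infty.\end{equation}

The symbol $X_j$ stands for a nonnegative random variable that does not depend on the drift, may change from line to line, and satisfies
$$\|X_j\|_{L^p(\P)}\le C_{p,\vv}2^{\vv j}\quad\text{for all }p<\infty,\ \vv>0,$$
with constants independent of $j,t$ and $L$. We write $X$ for $X_0$. Products, averages over $t$, powers of $j$, variables $X_i$ with $i\le j$, and sums $\sum_{m\ge j}2^{-\delta(m-j)}X_m$ with $\delta>0$ are again of the form $X_j$. In particular $\sum_j2^{-\delta j}X_j$ is of the form $X$.

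We use three standard facts.
\begin{itemize}
\item Bernstein's inequality: $\|F\|_{p'}\le C2^{jd(1/p-1/p')}\|F\|_p$ for $1\le p\le p'\le\infty$, if $F$ has frequencies $O(2^j)$.
\item Gaussian hypercontractivity: $\|Y\|_{L^p(\P)}\le(p-1)^{m/2}\|Y\|_{L^2(\P)}$ for $p\ge2$, if $Y$ lies in the Wiener chaoses of order at most $m$.
\item $\sum_p\<p\>^{-\alpha}\<k-p\>^{-\alpha'}\le C\<k\>^{d-\alpha-\alpha'}$, if $\alpha,\alpha'<d<\alpha+\alpha'$.
\end{itemize}
The first two show that a random field $F$ with frequencies $O(2^j)$ and values in chaoses of bounded order satisfies
\begin{equation}\label{SUP}\|F\|_\infty\le X_j\sup_x\|F(x)\|_{L^2(\P)}.\end{equation}

\section{Proof of Theorem \ref{T1}}

\begin{proof}[Proof of Theorem \ref{T1}] We verify (i) and (ii) with $u^*=0$ and
$$a(u)=\E\int Q(Z_L)\,\d x,\qquad b(u)=\ff12\E\int_0^L\|u_t\|_2^2\d t.$$
Let $\Theta=1+\|Z_L\|_{2n}^{2n}+\int_0^L\|u_t\|_2^2\d t$, so that $\E\Theta\le C(1+A(u))$. By the Cauchy-Schwarz inequality on each interval $(j-1,j]$, we have $\|Z_L\|_{H^1}^2\le\Theta$. Hence (ii) holds for the $L^2$ norm with $q=2n$, and for the $H^1$ norm with $q=2$.

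To prove (i), expand
$$\wick{P}(W_L+Z_L)=\sum_\alpha\ff1{\alpha!}\,\wick{W_L^\alpha}\,(\partial^\alpha P)(Z_L).$$
The terms that do not contain $Z_L$ go into $\kappa$. Apart from them and from $Q(Z_L)$, the sum is a fixed linear combination of terms $FZ_L^\beta$, where $F=\wick{W_L^\alpha}$ and $\beta$ is a multi-index with $1\le|\beta|\le2n-1$. For $\alpha\ne0$, the convolution estimate gives
$$\E|\hat F(k)|^2\le C\,\widehat{G_L^{|\alpha|}}(k)\le C_\vv\<k\>^{-2+\vv}.$$
By stationarity and \eqref{SUP}, $\|\Pi_{j+n}F\|_\infty\le X_j$. This is trivially true for $\alpha=0$.

The function $Z_j^\beta-Z_{j-1}^\beta$ has frequencies $|k|_\infty\le2^{j+n}$. By H\"older's inequality and \eqref{RI},
\begin{align*}
\|Z_j^\beta-Z_{j-1}^\beta\|_1&\le C\|Z_L\|_{2n}^{|\beta|-1}\|z_j\|_n
\le C\Theta^{1-\ff1n}\|z_j\|_2^{\ff1n}\|z_j\|_{2n}^{1-\ff1n}\\
&\le C2^{-j/n}\Theta^{1-\ff1{2n^2}}.
\end{align*}
Summing over $j$, we obtain $|\int FZ_L^\beta\,\d x|\le X\Theta^{1-1/(2n^2)}$. By Young's inequality, its expectation is at most $\vv A(u)+C_\vv$ for every $\vv>0$. So (i) holds with $M$ independent of $L$.

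Now \eqref{SLS} follows from \eqref{SLS'} with $q=2n$. Proposition \ref{P2} gives \eqref{LSs} for $s=1$, and hence for $s\in[0,1]$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

For $d=3$ the reference drift cannot be zero. The change of drift below follows \cite{BG}, where the scalar model with a smooth cutoff is treated.

Let $Q',Q'',Q'''$ be the derivatives of $Q$, and set
$$\W_t^3=\wick{Q'}(W_t),\qquad\W_t^2=\wick{Q''}(W_t),\qquad\W_t^1=Q'''(W_t).$$
These are martingales with values in fields of vectors, symmetric matrices and symmetric $3$-tensors. Let
$$\sigma_t(k)=\widehat{\dot G_tG_t^2}(k),\qquad\beta_t=\ff13\int G_t^3\,\d x=\int_0^t\sigma_r(0)\,\d r,$$
and define
\begin{gather*}
\xi_j=-\int_{j-1}^jJ_t^2\W_t^3\,\d t,\qquad F_t=\sigma_t(0)\Lambda W_t-\W_t^2J_t^2\W_t^3,\qquad H_j=\W_j^1[\xi_j,\cdot,\cdot],\\
S_t(y,y')=\<J_t(\W_t^2y),J_t(\W_t^2y')\>-\sigma_t(0)\<y,\Lambda y'\>.
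\end{gather*}
In this section $i=\lfloor j/7\rfloor$.

\begin{lem}\label{L2} The following estimates hold.
\begin{enumerate}
\item[$(1)$] $\|W_t\|_\infty+\|\W_t^1\|_\infty\le X_j2^{j/2}$, $\ \|\W_t^2\|_\infty\le X_j2^j$, and $\|\xi_j\|_\infty\le X_j2^{-j/2}$.
\item[$(2)$] $\|D_mF_t\|_2\le X_j2^{3m/2-j}$ for $m\le j$, and $\|\Pi_{i+1}H_j\|_\infty\le X_j2^{-j/2}$.
\item[$(3)$] $|S_t(y,y')|\le X_j\|y\|_2\|y'\|_2$, and $|S_t(y,y)|\le X_j2^{-j/14}\|y\|_2^2$ if $y=\Pi_iy$.
\end{enumerate}
\end{lem}

\begin{proof} Summation in Fourier space gives
\begin{equation}\label{GB}
G_t(0)\le C2^j,\quad\widehat{G_t^2}(k)\le\ff C{\<k\>},\quad\widehat{G_t^3}(k)\le Cj,\quad\widehat{\dot G_tG_t}(k)\le C2^{-j},
\end{equation}
and $0\le\sigma_t(k)\le C$. We also have
\begin{equation}\label{SI}|\sigma_t(k)-\sigma_t(0)|\le C|k|2^{-j}.\end{equation}
It suffices to check this for $j\ge2$ and $|k|_\infty\le2^{j-2}$. Then the difference is $\sum_p\{g_t(k+p)-g_t(p)\}\widehat{G_t^2}(p)$, and only $|p|_\infty>2^{j-2}$ contribute, for which $\widehat{G_t^2}(p)\le C2^{-j}$. A unit shift changes $g_t$ by $O(4^{-j})$ at $O(4^j)$ boundary points of its support, and by $O(8^{-j})$ at $O(8^j)$ other points. Hence $\sum_p|g_t(k+p)-g_t(p)|\le C|k|$, and \eqref{SI} follows.

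(1) The pointwise variances of $W_t$, $\W_t^2$ and $J_t^2\W_t^3$ are bounded by $C2^j$, $C4^j$ and $C\sum_kg_t(k)^2\widehat{G_t^3}(k)\le Cj2^{-j}$. Apply \eqref{SUP}.

(2) Consider a field $\int K(x-y)\,\wick{W_t(x)^aW_t(y)^b}\,\d y$, where the Wick product contains $a$ components at $x$ and $b$ components at $y$. Since symmetrizing a Wiener kernel decreases its norm, the second moment of its $k$-th Fourier coefficient is at most
\begin{equation}\label{WI}C\sum_p|\hat K(p)|^2\,\widehat{G_t^a}(k-p)\,\widehat{G_t^b}(p).\end{equation}
By Wick's formula, $\W_t^2J_t^2\W_t^3$ is a linear combination of such fields with $(a,b,K)$ equal to $(2,3,\dot G_t)$, $(1,2,\dot G_tG_t)$ and $(0,1,\dot G_tG_t^2)$. By \eqref{GB}, the first two types give $O(j4^{-j})$ in \eqref{WI}. The third comes from the double contraction of $\W_t^2(x)\W_t^3(y)$, which equals $G_t(x-y)^2\Lambda W_t(y)$. So the first chaos component of $\hat F_t(k)$ is $\{\sigma_t(0)-\sigma_t(k)\}\Lambda\hat W_t(k)$. By \eqref{SI}, its second moment is $O(4^{-j})$.

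Similarly, $\W_j^1[J_t^2\W_t^3,\cdot,\cdot]$ consists of fields of types $(1,3,\dot G_t)$ and $(0,2,\dot G_tG_t)$, with $W_j$ in place of $W_t$ at the point $x$. They give $O(j8^{-j})$ and $O(4^{-j})$. Thus
$$\E|\hat F_t(k)|^2+\E|\hat H_j(k)|^2\le Cj4^{-j}.$$
Sum over $k$ and use hypercontractivity, noting that $2^{3i-j}\le2^{-j/2}$.

(3) The first bound follows from (1). For the second, let $e,e'$ belong to the real trigonometric orthonormal basis of the range of $\Pi_i$. Since $\E[\W_t^2(x)\W_t^2(y)]=G_t(x-y)^2\Lambda$, \eqref{SI} gives $|\E S_t(e,e')|\le C2^{i-j}$. As a function of $W_t$, the variable $S_t(e,e')$ has a gradient of $L^2$ norm at most
$$C\|\W_t^1\|_\infty4^{-j}\|\W_t^2\|_\infty\le X_j2^{-j/2}.$$
The covariance operator of $W_t$ is at most the identity. So the Gaussian Poincar\'e inequality and hypercontractivity yield $|S_t(e,e')|\le X_j2^{-j/2}$. The range of $\Pi_i$ has dimension $O(8^i)$. Therefore the Hilbert-Schmidt norm of $S_t$ on it is at most $X_j2^{3i-j/2}\le X_j2^{-j/14}$.
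\end{proof}

For a drift $u$, define
$$\tilde u_t=u_t+J_t\W_t^3+J_t(\W_t^2Z_{j-1}),\qquad\Theta=1+\|Z_L\|_4^4+\int_0^L\|\tilde u_t\|_2^2\d t.$$
Then $z_j=\xi_j+\eta_j$, where
\begin{equation}\label{ETA}\eta_j=\int_{j-1}^j\big\{J_t\tilde u_t-J_t^2(\W_t^2Z_{j-1})\big\}\d t.\end{equation}
By Lemma \ref{L2}(1), $\|\eta_j\|_2\le X_j2^{-j}\Theta^{1/2}$. Also $\|\eta_j\|_2\le\|z_j\|_2+\|\xi_j\|_2\le X_j\Theta^{1/4}$. Interpolating, we get
\begin{equation}\label{E1}\|\eta_j\|_2\le X_j2^{-\theta j}\Theta^{\ff{1+\theta}4},\quad\theta\in[0,1].\end{equation}
The choice $\theta=1/2$ gives $\|z_j\|_2\le X_j2^{-j/2}\Theta^{3/8}$. Summing over the scales above $i$,
\begin{equation}\label{E2}\|Z_j-Z_i\|_2+\|Z_{j-1}-Z_i\|_2\le X_j2^{-j/14}\Theta^{3/8}.\end{equation}

\begin{lem}\label{L3} There is a number $\kappa$, which may depend on $L$, such that
$$\Big|\Psi(u)-\kappa-\E\Big[\int Q(Z_L)\,\d x+\ff12\int_0^L\|\tilde u_t\|_2^2\d t\Big]\Big|\le\E\big[X\Theta^{15/16}\big],\quad u\in\U.$$
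\end{lem}

\begin{proof} (a) We write $\equiv$ when the expectations of two expressions differ by a number that does not depend on $u$. Let $(P-Q)(y)=\ff12y\cdot\Lambda'y+v_0\cdot y+P(0)$ with $\Lambda'$ symmetric. Taylor's formula gives
\begin{align*}
V(\phi^u)\equiv{}&\<\W_L^3,Z_L\>+\ff12\<\W_L^2Z_L,Z_L\>+\ff16\int\W_L^1[Z_L,Z_L,Z_L]\,\d x+\int Q(Z_L)\,\d x\\
&+\big\<W_L+\tfrac12Z_L,(\beta_L\Lambda+\Lambda')Z_L\big\>+\<v_0,Z_L\>.
\end{align*}
Let $w_t=u_t+J_t\W_t^3$ and $Y_j=Z_j\otimes Z_j+Z_j\otimes Z_{j-1}+Z_{j-1}\otimes Z_{j-1}$. Since $\W^1,\W^2,\W^3$ are martingales and $Z$ is adapted with $\dot Z_t=J_tw_t-J_t^2\W_t^3$, we have
\begin{align*}
\<\W_L^3,Z_L\>+\ff12\int_0^L\|u_t\|_2^2\d t&\equiv\ff12\int_0^L\|w_t\|_2^2\d t,\\
\ff12\<\W_L^2Z_L,Z_L\>&\equiv\sum_j\Big(\int_{j-1}^j\<\W_t^2Z_{j-1},\dot Z_t\>\d t+\ff12\<\W_j^2z_j,z_j\>\Big),\\
\int\W_L^1[Z_L,Z_L,Z_L]\,\d x&\equiv\sum_j\int\W_j^1[z_j,Y_j]\,\d x.
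\end{align*}
Put $\Lambda_j=\beta_j\Lambda+\Lambda'$, so that $|\Lambda_j|\le Cj$. The ranges of the $D_j$ are orthogonal, and summation by parts gives
\begin{multline*}
\big\<W_L+\tfrac12Z_L,\Lambda_LZ_L\big\>\\
=\sum_j\Big(\int_{j-1}^j\sigma_t(0)\big\<W_t+\tfrac12Z_{j-1},\Lambda Z_{j-1}\big\>\d t+\big\<D_jW_L+\tfrac12z_j,\Lambda_jz_j\big\>\Big).
\end{multline*}
Finally, we complete the square:
$$\ff12\|w_t\|_2^2+\<\W_t^2Z_{j-1},J_tw_t\>=\ff12\|\tilde u_t\|_2^2-\ff12\|J_t(\W_t^2Z_{j-1})\|_2^2.$$
Add these identities, substitute $z_j=\xi_j+\eta_j$, and drop terms that do not depend on $u$. The result is
$$\ell(u)\equiv\int Q(Z_L)\,\d x+\ff12\int_0^L\|\tilde u_t\|_2^2\d t+\<v_0,Z_L\>+\sum_j(R_j^1+R_j^2+R_j^3+R_j^4),$$
where
\begin{align*}
R_j^1&=\int_{j-1}^j\sum_{m<j}\<D_mF_t,\eta_m\>\d t,\qquad R_j^2=-\ff12\int_{j-1}^jS_t(Z_{j-1},Z_{j-1})\,\d t,\\
R_j^3&=\big\<(\W_j^2+\Lambda_j)(\xi_j+\tfrac12\eta_j)+\Lambda_jD_jW_L,\ \eta_j\big\>,\qquad R_j^4=\ff16\int\W_j^1[z_j,Y_j]\,\d x.
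\end{align*}

(b) Clearly $|\<v_0,Z_L\>|\le C\Theta^{1/4}$. Lemma \ref{L2} and \eqref{E1} with $\theta=3/4$ give
\begin{align*}
|R_j^1|&\le\sum_{m<j}X_j2^{3m/4-j}\Theta^{7/16}\le X_j2^{-j/4}\Theta^{7/16},\\
|R_j^3|&\le X_j\big(2^{j/2}\|\eta_j\|_2+2^j\|\eta_j\|_2^2\big)\le X_j2^{-j/4}\Theta^{7/8}.
\end{align*}
In $R_j^2$ we replace $Z_{j-1}$ by $Z_i$. By Lemma \ref{L2}(3) and \eqref{E2},
$$|R_j^2|\le X_j\|Z_{j-1}-Z_i\|_2\|Z_L\|_2+X_j2^{-j/14}\|Z_L\|_2^2\le X_j2^{-j/14}\Theta^{5/8}.$$
For $R_j^4$, note that $\|Y_j\|_2\le C\Theta^{1/2}$ by \eqref{RI}. By \eqref{E2}, we also have $\|Y_j-3Z_i\otimes Z_i\|_1\le X_j2^{-j/14}\Theta^{5/8}$. Moreover, $\|H_j\|_\infty\le X_j$, and $Z_i\otimes Z_i$ has frequencies $|k|_\infty\le2^{i+1}$. Splitting $z_j=\eta_j+\xi_j$, we obtain
\begin{align*}
|R_j^4|&\le C\big(\|\W_j^1\|_\infty\|\eta_j\|_2\|Y_j\|_2+\|H_j\|_\infty\|Y_j-3Z_i\otimes Z_i\|_1+\|\Pi_{i+1}H_j\|_\infty\|Z_i\|_2^2\big)\\
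&\le X_j2^{-j/14}\Theta^{15/16}.
\end{align*}
Summation over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}] (a) Define the reference drift, one scale after another, by
$$u_t^*=-J_t\W_t^3-J_t(\W_t^2Z_{j-1}^*),\qquad Z^*=I(u^*).$$
Then $u^*\in\U$ and $\widetilde{u^*}=0$. We claim that $\|Z_L^*\|_4\le X$.

Let $\vartheta_j=4^{1-j}\int_{j-1}^j\|\W_t^2\|_\infty\d t$. By \eqref{ETA}, $\|\eta_j^*\|_2\le\vartheta_j\|Z_{j-1}^*\|_2$. Hence
$$\|Z_L^*\|_2\le\prod_j(1+\vartheta_j)\sum_j\|\xi_j\|_2.$$
Bernstein's inequality gives $\|\W_t^2\|_\infty\le C2^{j/2}\|\W_t^2\|_6$. By hypercontractivity, $\|\vartheta_j\|_{L^p(\P)}\le Cp2^{-j/2}$ with $C$ independent of $p\ge1$. H\"older's inequality with exponents $pj(j+1)$ now yields
$$\Big\|\prod_j(1+\vartheta_j)\Big\|_{L^p(\P)}\le\prod_{j\ge1}\big(1+Cpj(j+1)2^{-j/2}\big)<\infty.$$
So $\|Z_L^*\|_2\le X$ and $\|\eta_j^*\|_2\le X_j2^{-j}$. The claim follows, since
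$$\|Z_L^*\|_4\le\sum_j\big(\|\xi_j\|_\infty+C2^{3j/4}\|\eta_j^*\|_2\big)\le X.$$

(b) For $h\in\U$ let $u=u^*+h$ and $v=I_L(h)$, so that $Z_L=Z_L^*+v$. The map $u\mapsto\tilde u$ is affine and vanishes at $u^*$, so $\tilde u$ is linear in $h$. Therefore
$$a(h)=\E\int Q(v)\,\d x,\qquad b(h)=\ff12\E\int_0^L\|\tilde u_t\|_2^2\d t$$
have the required homogeneity. By (a), $\E\Theta\le C(1+A(h))$, and for every $\vv>0$,
$$\Big|\E\int Q(Z_L)\,\d x-a(h)\Big|\le\vv a(h)+C_\vv.$$
Lemma \ref{L3} and Young's inequality then give (i), with $M$ independent of $L$.

Condition (ii) holds for the $L^2$ norm with $q=4$, because $\E\|v\|_2^4\le Ca(h)$. So \eqref{SLS} follows from Proposition \ref{P1}. For $s\in[0,1)$ choose $\theta\in(s,1)$. Since $D_jv=\eta_j-\eta_j^*$, \eqref{E1} and (a) give
$$\|v\|_{H^s}^2\le X\Theta^{\ff{1+\theta}2}\le\Theta+X.$$
Thus (ii) also holds for the $H^s$ norm with $q=2$, and Proposition \ref{P2} gives \eqref{LSs}.
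\end{proof}

\section{Proofs of Corollaries \ref{C1} and \ref{C2}}

\begin{proof}[Proof of Corollary \ref{C1}] We use the theorem of Davies and Simon \cite{DS}, see also \cite[Chapter 2]{D}. Suppose that a symmetric Markov semigroup with Dirichlet form $\EE$ satisfies $\Ent_\mu(f^2)\le r\EE(f)+B(r)\mu(f^2)$ for all $r>0$, with $B$ continuous and decreasing. Then for positive continuous $r(\cdot)$,
$$\log\|T_t\|_{L^2\to L^\infty}\le\int_2^\infty\ff{B(2r(p))}{p^2}\,\d p\quad\text{whenever}\quad t=\int_2^\infty\ff{r(p)}p\,\d p.$$
Take $B$ from \eqref{SLS} and $r(p)=t\log2/(\log p)^2$. By symmetry, $\sup p_t\le\|T_{t/2}\|_{L^2\to L^\infty}^2$, and \eqref{UC} follows.

Next, \eqref{LS} gives a spectral gap $\lambda\ge2/C$. As in \cite[Section 3.3]{W16}, for $t\ge1$,
$$\sup|p_t-1|\le\|T_{1/2}\|_{L^2\to L^\infty}\,\e^{-\lambda(t-1)}\,\|T_{1/2}\|_{L^1\to L^2}\le c\e^{-\lambda t}.$$
So $\nu T_t=f\mu_L$ with $|f-1|\le c\e^{-\lambda t}$. By the theorem of Otto and Villani \cite{OV} on the Euclidean space $(\HH_L,\|\cdot\|_{H^s})$, \eqref{LSs} implies
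$$\mathcal W_{2,s}(f\mu_L,\mu_L)^2\le C\mu_L(f\log f)\le C\mu_L((f-1)^2).$$
This proves \eqref{EC}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}] By Lemma \ref{L1}, $\mu_L$ is the law of $W_L+I_L(u^*)+I_L(h)$ for a drift $h$ with $\Psi(u^*+h)=0$. By \eqref{TS}, $A(h)\le4M$. Hence $I_L(h)$ has bounded second moment in $L^2$, and so does $I_L(u^*)$. Since $\E\|W_L\|_{H^{-3/4}}^2$ is bounded and $H^{-3/4}$ embeds compactly in $H^{-1}$, the sequence is tight.

For a cylinder function, all integrands in \eqref{SLS} and \eqref{LSs} are bounded, continuous on $H^{-1}$, and independent of $L$ for large $L$. So both inequalities pass to every limit point. If the form is closable, they extend to the domain of the closure by Fatou's lemma. The proof of \eqref{UC} then applies without change. A bounded kernel on a probability space defines a Hilbert-Schmidt operator, so the spectrum is discrete. The spectral gap follows from \eqref{LS}.
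\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S. Aida, \emph{Uniform positivity improving property, Sobolev inequalities, and spectral gaps,} J. Funct. Anal. 158(1998), 152--185.

\bibitem{AR} S. Albeverio, M. R\"ockner, \emph{Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms,} Probab. Theory Relat. Fields 89(1991), 347--386.

\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{A variational method for $\Phi^4_3$,} Duke Math. J. 169(2020), 3339--3415.

\bibitem{BB} R. Bauerschmidt, T. Bodineau, \emph{Log-Sobolev inequality for the continuum sine-Gordon model,} Comm. Pure Appl. Math. 74(2021), 2064--2113.

\bibitem{BD} R. Bauerschmidt, B. Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures,} Comm. Pure Appl. Math. 77(2024), 2579--2612.

\bibitem{BoD} M. Bou\'e, P. Dupuis, \emph{A variational representation for certain functionals of Brownian motion,} Ann. Probab. 26(1998), 1641--1659.

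\bibitem{D} E. B. Davies, \emph{Heat Kernels and Spectral Theory,} Cambridge University Press, 1989.

\bibitem{DS} E. B. Davies, B. Simon, \emph{Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians,} J. Funct. Anal. 59(1984), 335--395.

\bibitem{DSS} J. Ding, J. Song, R. Sun, \emph{A new correlation inequality for Ising models with external fields,} Probab. Theory Relat. Fields 186(2023), 477--492.

\bibitem{F} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes,} Lecture Notes in Control and Inform. Sci. 69, Springer, 1985, 156--163.

\bibitem{KT} F. Kunick, P. Tsatsoulis, \emph{Gradient-type estimates for the dynamic $\varphi^4_2$-model,} preprint, 2022.

\bibitem{Le} J. Lehec, \emph{Representation formula for the entropy and functional inequalities,} Ann. Inst. H. Poincar\'e Probab. Statist. 49(2013), 885--899.

\bibitem{MW} J.-C. Mourrat, H. Weber, \emph{The dynamic $\Phi^4_3$ model comes down from infinity,} Comm. Math. Phys. 356(2017), 673--753.

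\bibitem{OV} F. Otto, C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality,} J. Funct. Anal. 173(2000), 361--400.

\bibitem{RW} M. R\"ockner, F.-Y. Wang, \emph{Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups,} J. Funct. Anal. 185(2001), 564--603.

\bibitem{R} O. S. Rothaus, \emph{Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities,} J. Funct. Anal. 64(1985), 296--313.

\bibitem{Si} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory,} Princeton University Press, 1974.

\bibitem{TW} P. Tsatsoulis, H. Weber, \emph{Spectral gap for the stochastic quantization equation on the 2-dimensional torus,} Ann. Inst. H. Poincar\'e Probab. Statist. 54(2018), 1204--1249.

\bibitem{W14} F.-Y. Wang, \emph{Criteria of spectral gap for Markov operators,} J. Funct. Anal. 266(2014), 2137--2152.

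\bibitem{W16} F.-Y. Wang, \emph{Exponential contraction in Wasserstein distances for diffusion semigroups with negative curvature,} arXiv preprint, March 2016.

\end{thebibliography}
\end{document}
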